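\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\O{{\mathcal O}}
\def\Disc{{\rm Disc}}
\def\Res{{\rm Res}}
\def\Tr{{\rm Tr}}
\def\Cl{{\rm Cl}}
\def\Sel{{\rm Sel}}
\def\Gal{{\rm Gal}}
\def\adj{{\rm adj}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{On the number of octic fields of bounded discriminant having Galois group $W(D_4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Malle's conjecture over $\Q$ for the Weyl group $W(D_4)=2^3\rtimes S_4$ in its action on eight points. The number of octic fields with this Galois group and discriminant at most $X$ is asymptotic to $cX^{1/2}\log X$, where $c$ is an explicit product of local masses.

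The proof needs a bound for the average 2-torsion in the class groups of quartic fields that loses less than one logarithm. We obtain it by attaching two binary quadratic forms to each pair of 2-Selmer classes of a cubic field. Once these two forms are fixed, the binary cubic forms that can occur are governed by a small number of lattices.
\end{abstract}

\tableofcontents

\section{Introduction}

If $K$ is an $S_n$-field of degree $n$, then the Galois group of $K(\sqrt\alpha)$ consists of signed permutations of $n$ letters. It lies in the Weyl group $W(D_n)$, where the number of sign changes is even, exactly when the norm of $\alpha$ is a square. For $n\le5$, fields having the full signed permutation group were counted by Kl\"uners \cite{Kl}. The group $W(D_3)$, which is $S_4$ acting on six points, is the subject of the recent paper \cite{6T7}. Our main result treats $W(D_4)$, the transitive group 8T39, of order 192.

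\begin{theorem}\label{main}
The number of isomorphism classes of octic fields having Galois group $W(D_4)$ and discriminant at most $X$ is asymptotic to
$$\frac{11}{192}\prod_p\Bigl(1-\frac1p\Bigr)^2m_p\cdot X^{1/2}\log X,
\qquad m_p=\frac1{192}\sum_{\varphi}|\Disc(\varphi)|_p^{1/2}.$$
Here $\varphi$ runs over the continuous homomorphisms $\Gal(\bar\Q_p/\Q_p)\to W(D_4)$, and $\Disc(\varphi)$ is the discriminant of the associated octic algebra. For $p\ge5$ we have $m_p=1+2p^{-1}+6p^{-2}+4p^{-3}$.
\end{theorem}

The smallest index of a nontrivial element of $W(D_4)\subset S_8$ is 2, and two conjugacy classes have this index. Thus $X^{1/2}\log X$ is the growth predicted by Malle \cite{Ma}. These two classes generate the group, so $W(D_4)$ is not \emph{concentrated} in the sense of Alberts, Lemke Oliver, Wang, and Wood \cite{ALWW}. Each quartic subfield $K$ accounts for a proportion zero of the count, and every range $|\Disc(K)|\approx X^t$ with $0<t<1/2$ contributes to the main term.

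Write $h_2(K)=|\Cl(K)[2]|$. The pointwise bound $h_2(K)\ll|\Disc(K)|^{0.2785}$ of Bhargava, Shankar, Taniguchi, Thorne, Tsimerman, and Zhao \cite{BSTTTZ}, valid in degrees 3 and 4, gives only $O(X^{0.64})$ in Theorem~\ref{main}. We use the following estimate instead.

\begin{theorem}\label{quartic}
The sum of $h_2(K)$ over the $S_4$-quartic fields with $|\Disc(K)|\le X$ is $O_\eps(X(\log X)^\eps)$.
\end{theorem}

By passing to cubic resolvents, we deduce this from a second moment.

\begin{theorem}\label{cubic}
The sum of $h_2(F)^2$ over the cubic fields with $|\Disc(F)|\le X$ is $O_\eps(X(\log X)^\eps)$.
\end{theorem}

We prove only these upper bounds, and not asymptotics, since they suffice for Theorem~\ref{main}. The first moment of $h_2(F)$ is due to Bhargava \cite{Bh}. For monogenized cubic fields ordered by height, the second moment was bounded by Bhargava, Shankar, and Swaminathan \cite{BSS}.

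To prove Theorem~\ref{cubic}, we represent a 2-torsion class by a small element generating the square of an ideal, as in \cite{BSTTTZ}. If $F$ is given by a binary cubic form $f$, this element is a binary quadratic form $q$, and the curves $f=0$ and $q=0$ in $\P^1_\Z$ meet everywhere with even multiplicity. Two classes give two forms $q_1,q_2$ of size $X^{1/6}$, so there are about $X$ possible pairs. We show that each pair comes from few $f$ on average. The reason is that two such forms $f,f'$ with the same local behavior satisfy an identity $c^2-ff'=q_1q_2q_3$, in which $q_3$ is a small representative of the product of the two classes.

Fixing a quadratic form and counting the associated cubic forms as lattice points is a device that Bhargava and Shnidman \cite{BS} applied to the Hessian. Our symmetric matrices come from the parametrization of 2-torsion classes by Bhargava \cite{BhII} and Wood \cite{Wo}. The passage from Theorem~\ref{quartic} to Theorem~\ref{main} follows the established pattern of counting over each subfield by class field theory; compare \cite{CT,ALWW,6T7}. Its analytic input is the averaged Chebotarev theorem of Lemke Oliver and Smith \cite{LS}.

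\section{Preliminaries}

Throughout, $C$ denotes a large constant and $\eps$ a small one, and both may change from line to line. We put $H=X^{1/4}$. For a primitive integral binary form $\phi$, we write $Z_\phi\subset\P^1_\Z$ for its zero scheme.

\subsection{Binary cubic forms}

Given $s\ge1$, let $\|\phi\|$ be the largest absolute value of a coefficient of $\phi(sx,y/s)$. We have $\|\phi\phi'\|\asymp\|\phi\|\|\phi'\|$. The substitution has determinant 1, so it preserves discriminants and resultants.

By the Delone--Faddeev correspondence, each cubic field $F$ has an irreducible integral binary cubic form $f$ with $Z_f\cong{\rm Spec}\,\O_F$. Reduction theory gives a compact set $\Omega$ of real cubic forms of nonzero discriminant with the following property. If $X/2<|\Disc(F)|\le X$, then for some power of two $s$ with $1\le s\ll H^{1/3}$, at least $s^2$ forms $f$ for $F$ satisfy
\begin{equation}\label{red}
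H^{-1}f(sx,y/s)\in\Omega.
\end{equation}
Indeed, take a form in a Siegel set together with its translates $f(x+ny,y)$ for $0\le n<s^2$. Let $\mathcal F(s)$ be the set of forms of cubic fields that satisfy (\ref{red}).

Let $f\in\mathcal F(s)$ have leading coefficient $a$. Write $F=\Q(\theta)$ with $f(\theta,1)=0$, and put $J=\O_F+\theta\O_F$. Then $NJ=1/|a|$, we have $J^2=\Z+\Z\theta+\Z\theta^2$, and the inverse different is $J/f_x(\theta,1)$; see \cite{Wo}.

\subsection{Selmer classes and quadratic forms}

Let $\Sigma_F$ be the group of $\delta\in F^\times/F^{\times2}$ having positive norm such that $\delta\O_F=I^2$ for some ideal $I$. It surjects onto $\Cl(F)[2]$. Put $L_\delta=JI^{-1}$. Each $\lambda\in L_\delta$ defines an integral binary quadratic form $q$ by
$$q(\theta,1)=\delta\lambda^2.$$
Let subscripts $j$ denote conjugates, and set
$$n_j=\max(s,|\theta_j|/s),\qquad|\lambda|=\max_j|\delta_j|^{1/2}|\lambda_j|/n_j.$$
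The roots of a form in $\Omega$ are well separated, so $\|q\|\asymp|\lambda|^2$. Since $n_1n_2n_3\asymp H/|a|$, the lattice $L_\delta$ has covolume $\asymp H$. Its successive minima $\mu_1(\delta)\le\mu_2(\delta)\le\mu_3(\delta)$ therefore have product $\asymp H$. We choose a shortest vector $\lambda$ and call the resulting form $q_\delta$. Thus $\|q_\delta\|\asymp\mu_1^2\ll H^{2/3}$.

\begin{lemma}\label{forms}
The form $q=q_\delta$ has the following properties.
\begin{itemize}
\item[\rm(a)] It vanishes to even order at every closed point of $Z_f$.
\item[\rm(b)] Its content is a squarefree product of primes that ramify in $F$.
\item[\rm(c)] If $\delta\ne1$, then $\Disc(q)\ne0$. Distinct classes give nonproportional forms.
\item[\rm(d)] There are a symmetric $2\times2$ matrix $M=(m_{jk})$ and a vector $u$, both of integral linear forms, with $q=-\det M$ and $f\equiv u^t\adj(M)u\pmod q$, and
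$$\|m_{11}\|\ll H/\mu_3^2,\qquad\|m_{12}\|\ll H/(\mu_2\mu_3),\qquad\|m_{22}\|\ll H/\mu_2^2.$$
\end{itemize}
\end{lemma}

\begin{proof}
The divisor of $q$ on $Z_f$ is $(\lambda L_\delta^{-1})^2$. This gives (a), and also (b), because $\lambda\notin pL_\delta$ for every $p$. Elements of $\Sigma_F$ have square norm, so a class in $\Sigma_F$ containing a rational number is trivial. This gives (c).

For (d), consider the pairing on $I$ given by
$$\mathcal M(b,b')=\Tr\frac{(x-\theta y)\,bb'}{\delta f_x(\theta,1)}.$$
Its values are integral linear forms, and its determinant is $-f$. The lattices $I$ and $L_\delta$ are dual under $\Tr(b\lambda/f_x(\theta,1))$. By partial fractions, the inverse form $\mathcal M^{-1}$ takes the value $q/f$ at $\lambda$.

Extend $\lambda$ to a reduced basis of $L_\delta$, with dual basis $b_1,b_2,b_3$. Let $M$ be the matrix of $\mathcal M$ on $b_3,b_2$. Then $\det M=-q$, and expanding $\det\mathcal M$ gives the congruence. Finally, put $|b|=\max_j|b_j|/|\delta_j|^{1/2}$, the maximum being over conjugates. As $|f_x(\theta_j,1)|\asymp Hn_j$, the $k$th dual basis vector has length $\asymp H/\mu_k$, and $\|\mathcal M(b,b')\|\ll|b||b'|/H$.
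\end{proof}

Call $(f,\delta_1,\delta_2)$ an \emph{admissible triple} if $f\in\mathcal F(s)$, the classes $\delta_1$, $\delta_2$, and $\delta_3=\delta_1\delta_2$ are nontrivial, and $\mu_1(\delta_3)\ge\max(\mu_1(\delta_1),\mu_1(\delta_2))$. Every subgroup of order 4 in $\Sigma_F$ gives such a triple. There are $O(X)$ cubic fields of discriminant at most $X$, so
\begin{equation}\label{triples}
\sum_{X/2<|\Disc(F)|\le X}h_2(F)^2\ll X+\sum_s s^{-2}\,\#\{\mbox{admissible triples for }s\}.
\end{equation}

\section{On cubic forms tangent to two given quadratic forms}

Fix $s$ and a pair $(q_1,q_2)$. Let $\mathcal A$ be the set of $f$ that occur in an admissible triple with $q_{\delta_i}=q_i$. The triple is determined by $f$. We write
$$q_i=e_ig_i,\quad w=g_1g_2,\quad S_i=\|q_i\|,\quad\Delta_i=\Disc(q_i),\quad R=\Res(q_1,q_2),$$
where $e_i$ is the content of $q_i$.

\subsection{Packets}

A subset of $\mathcal A$ is a \emph{packet} if, for any two of its members $f,f'$, there is an integral cubic form $c$ with $ff'\equiv c^2\pmod w$ and $\|c\|\le CH$.

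\begin{lemma}\label{packet}
A packet has $O\bigl(e_1e_2\gcd(e_1,e_2)H^2(S_1S_2)^{-3/2}\bigr)$ elements.
\end{lemma}

\begin{proof}
Fix $f$ in the packet, and write $q_i(\theta,1)=\delta_i\lambda_i^2$. For any member $f'$ we have $c^2-ff'=wq_3$, where $q_3$ is integral and $\|q_3\|\ll e_1e_2H^2/(S_1S_2)$. Put $\lambda=c(\theta,1)/(\delta_3\lambda_1\lambda_2)$. Then
$$\delta_3\lambda^2=q_3(\theta,1)/(e_1e_2).$$
Hence $|\lambda|\ll H/\sqrt{S_1S_2}$ and $\lambda\in\mathfrak r^{-1}L_{\delta_3}$, where $\mathfrak r^2$ is the largest square ideal dividing $e_1e_2$. Note that $N\mathfrak r\le e_1e_2\gcd(e_1,e_2)$.

By admissibility, $\mu_3(\delta_3)\ll H/\mu_1(\delta_3)^2\ll H/\sqrt{S_1S_2}$. So the number of possible $\lambda$ is $O(N\mathfrak r\cdot H^2(S_1S_2)^{-3/2})$. Now $\lambda$ determines $c$ up to an integer multiple of $f$, which leaves $O(1)$ choices. Finally $c$ determines $f'$, since $f$ is coprime to the quartic $w$.
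\end{proof}

We next cut $\mathcal A$ into packets. Let $E$ be the ring of functions on $Z_w\otimes\Q$. Say that $f$ and $f'$ lie in the same \emph{square class} if $f/f'\in E^{\times2}$. In each square class, choose a member $f_0$ and square roots $\gamma_f\in E^\times$ of $f/f_0$. Let $c(f,f')$ be the rational cubic form congruent to $f_0\gamma_f\gamma_{f'}$ modulo $w$. Its square is $ff'$ modulo $w$.

Restriction identifies integral cubic forms with sections of $\O(3)$ on $Z_w$, because $\O(-1)$ has no cohomology on $\P^1_\Z$. So the integrality of $c(f,f')$ may be tested at the closed points of $Z_w$. It is automatic at the regular points.

\subsection{Integrality at a prime}

Let $\xi$ be a closed point of $Z_w$ above $p$, with completed local ring $\O$. Call a subset of a square class \emph{integral at $\xi$} if all of its forms $c(f,f')$ are integral there.

For $f\in\mathcal A$, let $m\ge0$ be the intersection multiplicity of $Z_f$ and $Z_w$ at $\xi$. Let $\mathfrak a\subset\O$ be the ideal of the subscheme of $Z_f$ of length $\lceil m/2\rceil$ at $\xi$.

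If $Z_f$ passes through $\xi$ and is unramified there, let $\theta$ be a root of $f$ reducing to $\xi$. Let $\nu_1\ge\dots\ge\nu_4\ge0$ be the valuations of the distances in $\P^1(\bar\Q_p)$ from $\theta$ to the four roots of $w$. Then $m=\nu_1+\dots+\nu_4$. We set
$$\kappa=\lfloor(\nu_3+\nu_4+\iota)/2\rfloor,$$
where $\iota\in\{0,1\}$ is the parity of $m$. Here $\iota=1$ only if $p\,\|\,e_1e_2$. If $Z_f$ misses $\xi$ or is ramified at $\xi$, we set $\kappa=0$.

\begin{lemma}\label{local}
Within a square class, the following statements hold.
\begin{itemize}
\item[\rm(a)] The forms with given $m$ and $\mathfrak a$ split into $O(1)$ sets integral at $\xi$.
\item[\rm(b)] The forms with given $m$ and with $\kappa\le k$ yield $O(p^k)$ ideals $\mathfrak a$.
\item[\rm(c)] Suppose $R\ne0$, and let $v=v_p(\Disc(w))$. The forms with $m>C(v+1)$ split into $O(1)$ sets integral at $\xi$.
\end{itemize}
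\end{lemma}

\begin{proof}
(a) The ring $\O/f$ is a quotient of length $m$ of a discrete valuation ring. Let $\mathfrak b\supset\mathfrak a$ be the ideal of the subscheme of length $\lfloor m/2\rfloor$. It is determined by $m$ and $\mathfrak a$, and it is the annihilator of $\mathfrak a$ modulo $f$. Thus
$$\{z\in\O\otimes\Q:z\mathfrak a\subset\O\}=f^{-1}\mathfrak b.$$
So two forms with the same $m$ and $\mathfrak a$ have $f'/f\in B^\times$, where $B={\rm End}(\mathfrak b)$ is a $\Z_p$-order of rank at most 4. The groups $B^\times/B^{\times2}$ and $\mu_2(\O\otimes\Q)$ have bounded order. Hence the $\gamma_f$ lie in $O(1)$ cosets of $B^\times$. Within one coset, $c(f,f')=f\gamma_{f'}/\gamma_f\in\mathfrak b\subset\O$.

(b) Suppose first that $Z_f$ is unramified at $\xi$. Choose the root $\rho$ of $w$ nearest to $\theta$. Each $\nu_j$ is the minimum of $\nu_1$ and the valuation of the distance from $\rho$ to the $j$th root. So $m$ determines $\nu_1$. The ideal $\mathfrak a$ depends only on $\theta$ modulo $p^{\lceil m/2\rceil}$, and
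$$\lceil m/2\rceil-\nu_1\le(\nu_3+\nu_4+\iota)/2.$$
If $\xi$ has degree 1, this leaves at most $p^k$ possibilities. If $\xi$ has degree 2, then $\nu_3=\nu_4=0$, and $\iota=0$ by Lemma~\ref{forms}(b), so it leaves one.

Now suppose that $Z_f$ is ramified at $\xi$. Take a coordinate $t$ vanishing at $\xi$. On $Z_f$, the function $t$ has order 1 and $p$ has order at least 2. If $Z_{g_i}$ is singular at $\xi$, then $g_i$ is a unit times $t^2$ modulo $(pt,p^2)$, and so has order 2 on $Z_f$. Take $i$ for which the order of $g_i$ is largest. If this order exceeds 2, then $Z_{g_i}$ is regular at $\xi$ and contains our subscheme. Otherwise the subscheme has length at most 2 and lies in the fiber $p=0$. There are thus at most three possibilities.

(c) Take a coordinate that is finite at $\xi$. Write $f=uf_\xi$, where $u\in\O^\times$ and $f_\xi$ is the monic factor of $f$ over $\Z_p$ belonging to $\xi$. Some root of $f_\xi$ agrees with some root $\rho$ of $w$ modulo $p^N$, where $N=\lfloor m/12\rfloor$. Since $f_\xi$ defines a maximal order, its discriminant has bounded valuation. For large $C$, Krasner's lemma shows that these two roots generate the same field. Therefore $f_\xi\equiv b\pmod{p^N}$, where $b$ is the minimal polynomial of $\rho$.

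Fix $b$ and the class of $u$ in $\O^\times/\O^{\times2}$, and write $u=u_0u_f^2$. Let $\tilde\O$ be the normalization of $\O$, so that $p^v\tilde\O\subset\O$. On the component of $\rho$ we have $b=0$ and $c(f,f')\equiv0\pmod{p^N}$. On every other component, $b$ has valuation at most $v$, so $f=u_0u_f^2b(1+O(p^{N-v}))$. There $\gamma_f/u_f$ is close to one of two opposite values, and we fix which one. We then have $c(f,f')\equiv u_0u_fu_{f'}b\pmod{p^v\tilde\O}$, so $c(f,f')\in\O$.
\end{proof}

\subsection{Boundedness at infinity}

After the substitution $(x,y)\mapsto(sx,y/s)$, let $d_1\le\dots\le d_4$ be the chordal distances from a root $\theta$ of $f$ to the roots of $w$. We put
$$P=\Delta_1\Delta_2R,\qquad r=|R|/(S_1S_2)^2,\qquad r'=|P|/(S_1S_2)^4.$$

\begin{lemma}\label{arch}
Let $0<\sigma\ll1$. In a square class, the forms all of whose roots satisfy $d_3d_4\ge\sigma$ split into $O(\sigma^{-1/2}\log^3X)$ sets on which $\|c(f,f')\|\ll H$. If $R\ne0$, then $\log X$ may be replaced by $\log(2+1/r')$.
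\end{lemma}

\begin{proof}
Make the substitution, divide $f$ by $H$, and divide $w$ by $\|w\|$. After one of $O(1)$ rotations, $f$ and $w$ are polynomials in one variable $t$ with bounded roots.

We cover the possible roots $\theta$ by discs, using a small constant $c_0$. Around each simple root $\rho$ of $w$, take the disc of radius $c_0|w'(\rho)|$. Around any other $\theta$, take the disc of radius $c_0\min(d_1,|w(\theta)|^{1/2})$. If a disc has radius $\varrho$, then $|w|\gg\varrho^2$ on the concentric circle of radius $2\varrho$.

We count the discs of the second kind that are needed. We have $d_1\gg X^{-C}$, because $\Res(f,w)$ was a nonzero integer before scaling. If $R\ne0$, we also have $d_1\gg\min_\rho|w'(\rho)|\gg r'$. The nearest root and the dyadic size of $d_1$ determine all the $d_j$ up to constants, and
$$d_1/|w(\theta)|^{1/2}\ll(d_3d_4)^{-1/2}.$$
So $O(1)$ discs cover each such range unless $d_3$ is small. This can happen for at most one root of $f$, which must then be real, and $O(\sigma^{-1/2})$ discs suffice for it. Prescribing a disc for each root of $f$ therefore gives the stated number of sets.

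For $f,f'$ in one set, $G=\sqrt{ff'}$ has a single-valued branch outside the three discs. Subdivide the set according to the signs of $\gamma_f$ at the roots of $w$, measured against branches of $\sqrt{f/f_1}$ for a fixed member $f_1$. We may then assume that $c=c(f,f')$ agrees with $G$, to the full multiplicity, at each root of $w$ outside the discs. Hermite's interpolation formula reads
$$c(z)=\sum_{w(\rho)=0}\mathop{\rm res}_{t=\rho}\,c(t)\frac{w(t)-w(z)}{(t-z)w(t)}.$$
Let $z$ be bounded. A root $\rho$ at the center of a disc contributes $O(|c(\rho)/w'(\rho)|)=O(1)$. For the other roots, replace $c(t)$ by $G(t)$, and write the sum as an integral over a large circle and three circles of radii $2\varrho$. On a small circle we have $G\ll\varrho$ and $|w|\gg\varrho^2$. So all four integrals are $O(1)$.
\end{proof}

Suppose that $R\ne0$. Let $n(R)$ be the largest integer whose fourth power divides $R$, and let $P_2$ be the squarefull part of $P$. With $\tau$ the divisor function, put
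$$\Lambda=n(R)\,r^{-1/4},\qquad V=\tau(P_2)^C\log^3(2+1/r').$$
Call $p$ \emph{nodal} if $p\,\|\,R$ and $p\nmid2\Delta_1\Delta_2$.

\begin{proposition}\label{class}
If $R\ne0$, then the number of forms in a square class is
$$\ll H^2(S_1S_2)^{-3/2}\cdot e_1e_2\,\Lambda\,V\cdot2^{\#\{\text{\rm nodal primes}\}}.$$
The number of square classes in $\mathcal A$ is $O(X^\eps)$.
\end{proposition}

\begin{proof}
Let $p$ be odd with $p^2\nmid P$. If $p$ is not nodal, then $Z_w$ is regular above $p$. If $p$ is nodal, then $Z_{q_1}$ and $Z_{q_2}$ cross transversally at one point. The curve $Z_f$ cannot be tangent to both, so it misses this point. The two values of $\gamma_f$ there agree up to a sign, and fixing that sign makes $c(f,f')$ integral.

At the remaining primes we use Lemma~\ref{local}. There are at most two singular points above $p$, and $\kappa>0$ at no more than one of them. The ultrametric inequality gives $2(\nu_3+\nu_4)\le v_p(\Res(g_1,g_2))$. Since $R=(e_1e_2)^2\Res(g_1,g_2)$, it follows that
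$$\kappa\le\lfloor v_p(R)/4\rfloor-v_p(\gcd(e_1,e_2)).$$
So these primes require $O(\tau(P_2)^Cn(R)/\gcd(e_1,e_2))$ sets in all. In the same way, the triangle inequality gives $d_3d_4\gg r^{1/2}$. The first claim now follows from Lemmas~\ref{packet} and~\ref{arch}.

By Lemma~\ref{forms}(a), each ratio $f/f'$ has even valuation at the primes of $E$ not dividing $2\Delta_1\Delta_2$. As $E$ is a product of two quadratic \'etale algebras, the second claim follows from genus theory.
\end{proof}

\section{On the 2-torsion in class groups of cubic and quartic fields}

We now estimate the right side of (\ref{triples}). The \emph{contribution} of a set of triples always includes the weight $s^{-2}$. We write $T_i=\|g_i\|=S_i/e_i$, and note that $T_i\gg1$ since $\Delta_i\ne0$. All sizes will be taken in dyadic ranges.

\subsection{The number of triples with vanishing resultant}

\begin{lemma}\label{zero}
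The triples with $R=0$ contribute $O(X^{35/36+\eps})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{forms}(c), we have $g_i=\ell\ell_i$ for pairwise nonproportional primitive linear forms $\ell,\ell_1,\ell_2$. Let $\|\ell\|\asymp a$. There are $O(1+b^2)$ primitive linear forms of norm at most $b$. All three forms have norm at least $1/s$, and the product of any two norms is $\gg1$. So there are $O(s^2(T_1T_2/a)^2)$ choices of $(\ell,\ell_1,\ell_2)$.

Put $k_i=|\Res(\ell,\ell_i)|$ and $A=|\Res(f,\ell)|\ll Ha^3$. The squarefree parts of $A$ and of $\Res(f,\ell_i)$ divide $e_1e_2k_1k_2$. Hence there are $O(X^\eps)$ square classes and $O(X^\eps(Ha^3)^{1/2})$ values of $A$. Fix one of each.

At primes not dividing $2Ak_1k_2\Res(\ell_1,\ell_2)$, the form $c(f,f')$ is integral. Indeed, the local rings of $Z_w$ there are $\Z_p$ or $\Z_p[t]/(t^2)$, and $f$ is a unit in the latter. At the other primes, the multiplicities $m$ can be prescribed in $O(X^\eps)$ ways in all, since $|\Res(f,w)|\le X^C$.

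We apply Lemma~\ref{local}(a),(b) and Lemma~\ref{arch}, using
$$\nu_3+\nu_4\le\min\bigl(2v_p(A),\,v_p(k_1k_2)\bigr),\qquad
d_3d_4\gg\max\Bigl(\frac{A^2}{H^2a^6},\,\frac{k_1k_2}{T_1T_2}\Bigr).$$
The term $\iota$ affects $\kappa$ only when $p$ divides $k=\gcd(e_1e_2,k_1k_2)$. So the number of packets is
$$\ll X^\eps k^{1/2}\min\bigl(Ha^3,(T_1T_2)^{1/2}\bigr)\le X^\eps k^{1/2}H^{1/6}a^{1/2}(T_1T_2)^{5/12}.$$
The mean of $k^{1/2}\gcd(e_1,e_2)$ over dyadic ranges of $e_1,e_2$ is $O(X^\eps)$. We multiply these estimates by that of Lemma~\ref{packet} and sum over $e_1,e_2$. The powers of $a$ cancel, leaving
$$X^\eps H^{8/3}(S_1S_2)^{1/2}(T_1T_2)^{5/12}\ll X^\eps H^{35/9}.\qedhere$$
\end{proof}

\subsection{The number of unbalanced triples}

Fix a small absolute constant $\eta>0$. A triple with $R\ne0$ is \emph{balanced} if the five quantities $s$, $H^{2/3}/S_1$, $H^{2/3}/S_2$, $e_1e_2$, and $\Lambda$ are all at most $X^\eta$.

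\begin{lemma}\label{unbal}
The unbalanced triples with $R\ne0$ contribute $O(X^{1-\eta/9})$.
\end{lemma}

\begin{proof}
By Proposition~\ref{class},
\begin{equation}\label{crude}
\#\mathcal A\ll X^\eps H^2(S_1S_2)^{-3/2}e_1e_2\Lambda.
\end{equation}
Fix $s,e_1,e_2$ and the sizes $T_1\le T_2$. Write $g_i=(a_i,b_i,c_i)$, so that $s^2|a_i|$, $|b_i|$, and $s^{-2}|c_i|$ are $O(T_i)$. Since $R\ne0$, the $a_i$ are not both zero. So there are $O(s^2(T_1T_2)^3)$ pairs $(g_1,g_2)$.

Write the vector of $2\times2$ minors of the pair as $k(\alpha,\beta,\gamma)$, where $k\ge1$, the vector $(\alpha,\beta,\gamma)$ is primitive, and $k\alpha=a_1b_2-a_2b_1$. Then $R=G^2R_0$, where $G=e_1e_2k$ and $R_0=\beta^2-\alpha\gamma$.

If $\alpha=0$, then $a_1a_2\ne0$, and there are $O(X^\eps s^2(T_1T_2)^2)$ pairs. As $\Lambda\le(S_1S_2)^{1/2}$, these contribute $O(X^{5/6+\eps})$ in all.

For the pairs with $\alpha\ne0$, we bound a moment of $\Lambda$. Let $\max(s^2|\alpha|,|\beta|,s^{-2}|\gamma|)\asymp Z$, so that $1\ll Z\ll T_1T_2/k$. Each value of $R_0$ comes from $O(X^\eps Z)$ vectors $(\alpha,\beta,\gamma)$. Each vector determines a lattice of rank two and covolume $\asymp Z$ containing $g_1$ and $g_2$. In it there are $O(1+T_1^2/Z)$ choices of the primitive vector $g_1$. Given $k$, there are then $O(T_2/T_1)$ choices of $g_2$. So each pair $(k,R_0)$ arises $O(X^\eps T_2^2)$ times.

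Let ${\rm sq}(G)$ be the largest square dividing $G$. Comparing Euler factors gives
$$\sum_{0<|R_0|\le N}n(G^2R_0)^{9/4}\le2N\sum_{n\ge1}n^{-7/4}\gcd(n^4,G^2)\ll X^\eps N\,{\rm sq}(G)\,G^{1/4}.$$
Moreover $r=k^2|R_0|/(T_1T_2)^2\ll1$. Summing over dyadic $N$ and over $k$, we obtain
\begin{align*}
\sum\Lambda^{9/4}&\ll X^\eps\,T_2^2(T_1T_2)^2\sum_k k^{-2}\,{\rm sq}(G)\,G^{1/4}\\
&\ll X^\eps\,\frac{T_2}{T_1}(T_1T_2)^3(e_1e_2)^{1/2}\gcd(e_1,e_2)^{3/2}.
\end{align*}
Together with the count of all pairs, this bounds $\sum\Lambda^{9/8}$ by the Cauchy--Schwarz inequality. We also have
$$\frac{T_2}{T_1}\le\frac{\max(S_1,S_2)}{\min(S_1,S_2)}\cdot\frac{e_1e_2}{\gcd(e_1,e_2)^2}.$$
By (\ref{crude}), the pairs with $\Lambda\asymp\Lambda_0$ therefore contribute
$$\ll X^{1+\eps}\cdot\frac{\min(S_1,S_2)}{H^{2/3}}\cdot s^{-1}(e_1e_2)^{-5/4}\Lambda_0^{-1/8}.$$
The lemma follows on summing over the unbalanced ranges.
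\end{proof}

\subsection{The number of balanced triples}

Here we cannot afford a factor $X^\eps$, so we count the matrices $M_1,M_2$ of Lemma~\ref{forms}(d) in place of the forms $q_1,q_2$. At a root of $q_i$, the quadratic form $\adj(M_i)$ has rank one, so its nonzero values agree modulo squares. Hence $(M_1,M_2)$ determines the square class of $f$.

Let $p$ be nodal. At the common root of $q_1$ and $q_2$ modulo $p$, the form $\adj(M_i)$ again has rank one, and represents a single class $\alpha_i\in\F_p^\times/\F_p^{\times2}$. Put $\chi_p=\bigl(\frac{\alpha_1\alpha_2}{p}\bigr)$, and put $\chi_p=0$ if $p$ is not nodal. This function of $(M_1,M_2)$ has period $p^2$. Its mean is zero, because multiplying $M_1$ by a nonresidue changes its sign.

If some $f$ gives rise to $(M_1,M_2)$, then its nonzero value at the common root lies in both classes, so $\chi_p=1$ for every nodal $p$. By Proposition~\ref{class}, the number of such $f$ is
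\begin{equation}\label{weight}
\ll H^2(S_1S_2)^{-3/2}\cdot e_1e_2\Lambda V\Pi,\qquad\mbox{where }\ \Pi=\prod_p(1+\chi_p).
\end{equation}

\begin{lemma}\label{density}
A set of pairs $(q_1,q_2)$ over $\Z_p$ of measure $t$ comes from a set of pairs $(M_1,M_2)$ of measure $O(t^{5/7})$, uniformly in $p$. The same holds over $\R$ for bounded $M_i$.
\end{lemma}

\begin{proof}
Consider the Fourier transform of the distribution of $m_{12}^2-m_{11}m_{22}$. At a symmetric matrix with elementary divisors $p^{-i},p^{-j}$, where $i\ge j\ge0$, it is a Gauss sum of size $O(p^{-3(i+j)/2})$. There are $O(p^{2i+j})$ such matrices modulo $\Z_p$. So the transform is bounded in $\ell^{7/5}$. By the Hausdorff--Young inequality, the distribution has a density bounded in $L^{7/2}$, and H\"older's inequality gives the claim.

Over $\R$ we use a Gaussian weight. At a matrix with eigenvalues $t_1,t_2$, the transform is $O((1+|t_1|)^{-3/2}(1+|t_2|)^{-3/2})$. This lies in $L^{7/5}$ for the measure $|t_1-t_2|\,dt_1dt_2$, and we conclude as before.
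\end{proof}

Fix $s$ and the sizes of the minima $\mu_k(\delta_i)$ in a balanced range. All these minima are $H^{1/3}X^{O(\eta)}$. So $(M_1,M_2)$ lies in a box $\mathcal B\subset\R^{12}$ of volume $\asymp(S_1S_2)^3$, whose sides are $X^{1/12+O(\eta)}$. When $\mathcal B$ is rescaled to a unit cube, $r$ and $r'$ become, up to constants, absolute values of fixed polynomials.

\begin{lemma}\label{sieve}
The sum of $e_1e_2\Lambda V\Pi$ over the integer points of $\mathcal B$ with $P\ne0$, with $e_1,e_2$ squarefree, and with $e_1e_2,\Lambda\le X^\eta$ is $O((S_1S_2)^3(\log X)^\eps)$.
\end{lemma}

\begin{proof}
Let $\vartheta>0$ be small. By H\"older's inequality, it is enough to prove two things: every moment of $V$ is bounded, and the mean of $(e_1e_2\Lambda\Pi)^{1+\vartheta}$ is $O_\vartheta((\log X)^{C\vartheta})$.

The proportion of points with $r'\le t$ is $O(t^{1/C}+X^{-1/13})$. So the logarithmic factor in $V$ has bounded moments. Apart from $O(1)$ primes, $P_2$ is a product of $O(1)$ squarefull numbers below $X^\eta$. Thus $\tau(P_2)\ll\tau(k)^C$ for some squarefull $k\mid P$ with $k\le X^\eta$. As a polynomial in $(q_1,q_2)$, $P$ is squarefree. By Lemma~\ref{density}, the condition $p^j\mid P$ therefore has density $O(\min(p^{-10/7},p^{-j/C}))$ for $j\ge2$. The sum over $k$ converges, which proves the claim about $V$.

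Next we fix $e_1$, $e_2$, and $n=n(R)$, and put $N=e_1e_2n^4$. A \emph{cell} is the intersection of a residue class modulo $N$ with a subcube of relative side $X^{-5\eta}$. As $r\gg X^{-4\eta}$, the size of $r$ is constant on each relevant cell. We claim that the mean of $\Pi^{1+\vartheta}$ on a cell is
\begin{equation}\label{cell}
\ll_\vartheta4^{\omega(N)}(\log X)^{C\vartheta}.
\end{equation}

We use Erd\H os's method for divisor sums. Let $z=X^{1/(\vartheta\log\log X)}$. The primes dividing $N$ and the primes above $z$ contribute a factor bounded by (\ref{cell}). For the other primes, write $(1+\chi_p)^{1+\vartheta}=1+u_p$. Then $|u_p|\le3$, the function $u_p$ vanishes unless $p\mid R$, and its mean is $O(\vartheta/p)$. Expand $\prod(1+u_p)=\sum_ku_k$. The terms with $k\le X^\eta$ have total mean $O((\log X)^{C\vartheta})$.

The remaining terms vanish unless $R$ has a squarefree $z$-smooth divisor $k\in(X^\eta,zX^\eta]$ prime to $N$. The proportion of such points is $\ll\sum C^{\omega(k)}/k$. By Rankin's trick, this is smaller than any power of $\log X$. On these points the remaining terms total at most $4^{\omega'(R)}$, where $\omega'$ counts prime factors not dividing $N$. This quantity has mean square $O((\log X)^C)$, again by passing to a divisor below $X^\eta$. The Cauchy--Schwarz inequality now gives (\ref{cell}).

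It remains to sum over cells. For random $(q_1,q_2)$ over $\Z_p$, the vector of minors is divisible by $p^j$ with probability $O(p^{-2j})$, and its direction is uniform. So $p^j\mid R$ has probability $O((j+1)p^{-j})$. Likewise, over $\R$ the set $r\le t$ has measure $O(t\log(2+1/t))$. By Lemma~\ref{density}, $r^{-(1+\vartheta)/4}$ is therefore integrable on the cube.

Now let $p^i\,\|\,e_1e_2$ and $p^j\,\|\,n$, where $0\le i\le2$. By Lemma~\ref{density}, this event has density $O(p^{-15i/7})$ if $j=0$, and $O((j+1)p^{-5(4j+i)/7})$ if $j\ge1$. After multiplication by $p^{(i+j)(1+\vartheta)}$, the sum over $(i,j)\ne(0,0)$ is $O(p^{-8/7+C\vartheta})$. So the resulting Euler product converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cubic}]
Given $S_i$, there are $O(\log(2+H^{2/3}/S_i))$ dyadic possibilities for the minima of $L_{\delta_i}$. By (\ref{weight}) and Lemma~\ref{sieve}, the balanced triples contribute
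$$\ll(\log X)^\eps\sum_ss^{-2}H^2\prod_{i=1}^2\sum_{S_i\ll H^{2/3}}S_i^{3/2}\log(2+H^{2/3}/S_i)\ll X(\log X)^\eps.$$
The theorem follows from (\ref{triples}) and Lemmas~\ref{zero} and~\ref{unbal}.
\end{proof}

\subsection{Quartic fields}

Let $K$ be an $S_4$-quartic field with cubic resolvent $F$. Then $\Disc(K)=\Disc(F)j_K^2$ for a positive integer $j_K$. The field $K$ is determined by a quadratic extension of $F$ whose relative discriminant has norm $j_K^2$; see \cite{CT}. There are $O(8^{\omega(j)}h_2(F))$ quadratic characters of $F$ unramified at the finite primes not dividing $2j$. So the number of $K$ with given $F$ and with $j_K=j$ is
\begin{equation}\label{mult}
O(8^{\omega(j)}h_2(F)).
\end{equation}
If $p\nmid2j_K$, then the inertia group $I_p$ fixes one of the four embeddings of $K$.

\begin{lemma}\label{compare}
We have $h_2(K)\ll16^{\omega(j_K)}h_2(F)$.
\end{lemma}

\begin{proof}
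Let $\F_2^4$ be the permutation module of $K$, and let $N$ be its submodule of vectors of even weight. An unramified quadratic character of $K$ is a class in $H^1(\Q,\F_2^4)$ that vanishes on every $I_p$. Its image in $H^1(\Q,\F_2)$ is unramified, hence zero, so the class lifts to $H^1(\Q,N)$. For $p\nmid2j_K$, both sequences
$$0\to N\to\F_2^4\to\F_2\to0,\qquad0\to\F_2\to N\to N/\F_2\to0$$
split over $I_p$. The first shows that the lift is unramified outside $2j_K$.

We count such lifts using the second sequence. The module $N/\F_2$ is a direct summand of the permutation module of $F$. So there are $O(8^{\omega(j_K)}h_2(F))$ possible images in $H^1(\Q,N/\F_2)$. Two lifts with the same image differ by a quadratic character of $\Q$ unramified outside $2j_K$, and there are $O(2^{\omega(j_K)})$ of these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quartic}]
By (\ref{mult}) and Lemma~\ref{compare}, the sum is
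$$\ll\sum_j128^{\omega(j)}\sum_{|\Disc(F)|\le X/j^2}h_2(F)^2.$$
Now apply Theorem~\ref{cubic}.
\end{proof}

\section{On octic fields having Galois group $W(D_4)$}

Put $Y=X^{1/2}$. For an $S_4$-quartic field $K$, put $D=|\Disc(K)|$. The algebras $K(\sqrt\alpha)$ with $N\alpha$ a square correspond to the characters
$$\psi:\A_K^\times/K^\times\A_\Q^\times\to\{\pm1\}.$$
Let $b(\psi)^2$ be the norm of the conductor of $\psi$. The absolute discriminant of $K(\sqrt\alpha)$ is then $(Db(\psi))^2$.

An octic $W(D_4)$-field has a unique quartic subfield $K$, and $K$ has no nontrivial automorphisms. So we must count the pairs $(K,\psi)$ with $Db(\psi)\le Y$ whose Galois group is all of $W(D_4)$. Let $N_K(B)$ be the number of such $\psi$ with $b(\psi)\le B$.

\subsection{A Dirichlet series}

Let $U_p=(\O_K\otimes\Z_p)^\times$ and $U_\infty=(K\otimes\R)^\times$. Let $\Sel(K)$ be the group of $\beta\in K^\times/K^{\times2}$ that generate the square of an ideal. It has order $2^{k_\infty}h_2(K)$, where $k_v$ denotes the number of places of $K$ above $v$. Each $\beta$ has a natural image in $U_v/U_v^2$.

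Consider a quadratic character of $\prod_vU_v$ that is trivial on $\prod_p\Z_p^\times\times\R^\times$. It extends to a character $\psi$ exactly when it kills $\Sel(K)$, and it then extends in $h_2(K)$ ways. By orthogonality,
\begin{equation}\label{series}
\sum_\psi b(\psi)^{-s}=2^{-k_\infty}\sum_{\beta\in\Sel(K)}\prod_vZ_v(\beta,s),\qquad Z_v(\beta,s)=\sum_\phi\phi(\beta)b(\phi)^{-s}.
\end{equation}
Here $\phi$ runs over the characters $U_v\to\{\pm1\}$ trivial on $\Z_p^\times$, or on $\R^\times$ if $v=\infty$.

Each $b(\phi)$ is an integer, since $\phi$ comes from an $\alpha$ whose norm has even valuation. Thus $Z_p(\beta,s)$ is a polynomial in $p^{-s}$ with constant term 1, and its degree and coefficients are bounded. For odd $p$, the characters $\phi$ are the Jacobi symbols modulo the squarefree ideals of norm $1$, $p^2$, or $p^4$. So for $p\nmid2D$, the coefficient of $p^{-s}$ is the trace of Frobenius on a six-dimensional representation $\rho_\beta$. This is the signed permutation representation on the symbols $\sqrt{\beta_i\beta_j}$, where $\beta_1,\dots,\beta_4$ are the conjugates of $\beta$.

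\begin{lemma}\label{rep}
The trivial representation occurs once in $\rho_\beta$ if $\beta\in\Q^\times K^{\times2}$, and does not occur otherwise. Every nontrivial irreducible constituent of $\rho_\beta$ cuts out a field containing the cubic resolvent $F$.
\end{lemma}

\begin{proof}
If $\beta$ is rational, then $\rho_\beta$ is the permutation representation on pairs. Its constituents have dimensions 1, 2, and 3, and the claims are clear.

In general, let $\pi$ be a constituent whose field does not contain $F$. Then $\ker\pi$ contains all elements of order 3 in the Galois group of $K(\sqrt\beta)$. These generate a group that is transitive on the six pairs, so $\pi$ is a character with values $\pm1$. Hence there are square roots $z_{ij}$ of $\beta_i\beta_j$ with $\sigma z_{ij}=\pi(\sigma)z_{\sigma i,\sigma j}$.

The number $z_{12}z_{13}z_{23}/(\beta_1\beta_2\beta_3)$ is $\pm1$, so $\pi$ is trivial on the stabilizer of 4. As $K$ has no quadratic subfield, $\pi$ is trivial. The four numbers of this form are then equal. After negating all the $z_{ij}$ if necessary, we may assume that they equal 1. It follows that $z_{ij}=x_ix_j$ for square roots $x_i$ of $\beta_i$, which are unique up to a common sign. Galois therefore permutes the $x_i$ up to a quadratic character of $\Q$, and so $\beta\in\Q^\times K^{\times2}$.
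\end{proof}

The rational classes in $\Sel(K)$ are generated by $-1$ and by the primes $p$ all of whose ramification indices are even. Put $Z_p^*(s)=Z_p(1,s)+Z_p(p,s)$ for these primes, and $Z_p^*(s)=Z_p(1,s)$ for the others. Put $Z_\infty^*=2^{1-k_\infty}Z_\infty(1,s)$. The rational classes contribute $\prod_vZ_v^*$ to (\ref{series}).

Let $K_v=K\otimes\Q_v$. Counting the extensions of each $\phi$ to $K_v^\times/\Q_v^\times$, we find in every case that
\begin{equation}\label{star}
Z_v^*(s)=2^{1-k_v}\sum_{\psi_v:\,K_v^\times/\Q_v^\times\to\{\pm1\}}b(\psi_v)^{-s}.
\end{equation}
We set
$$c(K)=Z_\infty^*\prod_p(1-1/p)Z_p^*(1).$$

\subsection{The number of octic fields having a given quartic subfield}

We use the following consequence of \cite[Theorem 1.9]{LS}. Fix $\eps>0$ and a bound on the degree. There is a set of \emph{exceptional} Galois fields, of which $O(\Delta^\eps)$ have discriminant at most $\Delta$, with the following property. For any other Galois field $N\ne\Q$ of bounded degree, and any faithful irreducible character $\chi$ of its Galois group,
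\begin{equation}\label{cheb}
\sum_{p\le x}\chi({\rm Frob}_p)\ll x\exp(-c_0\sqrt{\log x})\qquad\mbox{for }x\ge(\log|\Disc(N)|)^A.
\end{equation}
The sum is over unramified primes, and $A,c_0>0$ depend only on $\eps$ and the bound on the degree.

The fields in Lemma~\ref{rep} have degree at most 384 and discriminant at most $D^C$. Call $K$ \emph{good} if no exceptional field within these bounds contains $F$, and \emph{bad} otherwise. We choose $\eps$ so that the bad $K$ with $D\le Z$ have $O(Z^{1/100})$ distinct resolvents.

\begin{proposition}\label{fiber}
For all $K$ and all $B\ge1$, we have $N_K(B)\ll h_2(K)D^\eps B$. If $K$ is good, then
$$N_K(B)=c(K)B+O\Bigl(h_2(K)\frac{B(\log\log D)^C}{\log2B}\Bigr).$$
\end{proposition}

\begin{proof}
Write $\prod_pZ_p(\beta,s)=\sum a_\beta(n)n^{-s}$, and let $S_\beta(x)=\sum_{n\le x}a_\beta(n)$. We have $|a_\beta|\le a_1$. The standard bound for nonnegative multiplicative functions gives
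\begin{equation}\label{shiu}
S_1(x)\ll\frac x{\log2x}\exp\sum_{p\le x}\frac{a_1(p)}p.
\end{equation}
For $p\nmid2D$, the number $a_1(p)$ counts the primes of norm $p$ in a sextic field of discriminant at most $D^C$. The convexity bound for its zeta function at $1+1/\log2x$ shows that $S_1(x)\ll D^\eps x$. This proves the first claim.

Now let $K$ be good, and put $\ell=\log\log D$. Let $\epsilon_\beta$ be 1 if $\beta$ is rational, and 0 otherwise. By Lemma~\ref{rep} and (\ref{cheb}),
$$\sum_{p\le x}a_\beta(p)\log p=\epsilon_\beta x+O\bigl(x\min(1,\ell/\log2x)^3\bigr).$$
In particular, (\ref{shiu}) gives $S_1(x)\ll x\ell^C$. We apply Wirsing's argument. Expanding $\log n$ as a sum over prime powers gives
$$S_\beta(x)\log x=\sum_{n\le x}a_\beta(n)\sum_{p\le x/n}a_\beta(p)\log p+O(x\ell^C)=\epsilon_\beta\,x\,T(x)+O(x\ell^C),$$
where $T(x)=\int_1^xS_\beta(u)u^{-2}du$. If $\epsilon_\beta=0$, then $S_\beta(x)\ll x\ell^C/\log2x$.

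If $\epsilon_\beta=1$, then the derivative of $T(x)/\log x$ is $O(\ell^C/(x\log^2x))$. Hence $S_\beta(x)=c_\beta x+O(x\ell^C/\log2x)$ for some $c_\beta$. Letting $s\to1$ shows that $c_\beta=\prod_p(1-1/p)Z_p(\beta,1)$. Summing over $\beta$ in (\ref{series}) gives the stated formula for the number of all $\psi$ with $b(\psi)\le B$.

It remains to remove the $\psi$ whose Galois group is a proper subgroup of $W(D_4)$. Such a subgroup surjects onto $S_4$, so it contains no sign changes other than $\pm1$. Thus at a prime $p\nmid2D$, the character $\psi$ ramifies at all of the places above $p$ or at none. With $\sigma=1-1/(4\ell)$, the number of such $\psi$ is
$$\ll h_2(K)B^\sigma\prod_{p\nmid2D}(1+p^{-2\sigma})\prod_{p\mid2D}(1+Cp^{-\sigma})\ll h_2(K)\frac{B\ell^C}{\log2B}.\qedhere$$
\end{proof}

\subsection{The number of $W(D_4)$-octic fields of bounded discriminant}

We need two results on quartic fields. First, by \cite{Bh,BSW}, the number of $S_4$-quartic fields with $D\le Z$ and with prescribed completions at finitely many places is asymptotic to
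\begin{equation}\label{mass}
\frac Z2\sum_{K_\infty}\frac1{|{\rm Aut}(K_\infty)|}\prod_p\Bigl(1-\frac1p\Bigr)\sum_{K_p}\frac{|\Disc(K_p)|_p}{|{\rm Aut}(K_p)|},
\end{equation}
where the sums are over the permitted quartic algebras.

Second, Ellenberg, Pierce, and Wood \cite[Theorem 4.1]{EPW} count the non-$D_4$ quartic fields in which each prime dividing a squarefree integer $e$ either ramifies or has a prescribed unramified splitting type. The densities are those of (\ref{mass}), and the error is $O(e^{1/2+\eps}Z^{23/24+\eps})$.

\begin{proposition}\label{mean}
As $Z\to\infty$,
$$\sum_{K\ \text{\rm good},\ D\le Z}c(K)\sim\frac{11}{96}\prod_p\Bigl(1-\frac1p\Bigr)^2m_p\cdot Z.$$
\end{proposition}

\begin{proof}
By (\ref{mult}), Lemma~\ref{compare}, and the bound of \cite{BSTTTZ}, the fields with a given resolvent and with $D\le Z$ satisfy $\sum h_2(K)\ll Z^{0.56}$. Therefore
\begin{equation}\label{bad}
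\sum_{K\ \text{bad},\ D\le Z}h_2(K)\ll Z^{0.57}.
\end{equation}

Let $c_T(K)$ be the product defining $c(K)$, truncated to $p\le T$. A homomorphism $\Gal(\bar\Q_v/\Q_v)\to S_4$ has $2^{4-k_v}$ lifts to $W(D_4)$ for each character $\psi_v$ in (\ref{star}). Hence
$$\sum_{K_p}\frac{|\Disc(K_p)|_p\,Z_p^*(1)}{|{\rm Aut}(K_p)|}=m_p,\qquad
\sum_{K_\infty}\frac{Z_\infty^*}{|{\rm Aut}(K_\infty)|}=\frac1{24}+\frac18+\frac1{16}=\frac{11}{48}.$$
By (\ref{mass}) and (\ref{bad}), the proposition holds for $c_T$, with the product truncated to $p\le T$. The formula (\ref{mass}) also shows that the limiting mean of $c_T^2$ is bounded independently of $T$.

We now remove the truncation. Put $a_p=a_1(p)-1$ for $p\nmid2D$, and $a_p=0$ otherwise. The factor of $c(K)$ at $p$ is $1+a_p/p+O(p^{-2})$ if $p\nmid2D$. It is $1+O(1/p)$ if $p\nmid2j_K$, and it is always $O(1)$. Let $Q=(\log Z)^C$ with $C$ large. Call $K$ \emph{$T$-regular} if $j_K\le T$ and
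$$\Bigl|\sum_{T<p\le Q}\frac{a_p}p\Bigr|+\sum_{T<p\le Q,\ p\mid D}\frac1p\le T^{-1/4}.$$

Uniformly for $T\ge2$, all but $O(Z/T^{1/2})$ fields are $T$-regular. For the first condition, this follows from (\ref{mult}) and Bhargava's bound $\sum_{|\Disc(F)|\le Z}h_2(F)\ll Z$ \cite{Bh}. For the second, note that $a_p$ has mean zero on $S_4$. By \cite{EPW}, the first sum therefore has mean square $O(1/T)$, and the second has mean $O(1/T)$.

If $K$ is good and $T$-regular, then (\ref{cheb}) controls the primes above $Q$. We get $c(K)\ll T^\eps$. We also get $c(K)=c_T(K)(1+O(T^{-1/4})+o(1))$ for fixed $T$ as $Z\to\infty$. The first estimate, taken for all $T$, shows that $c(K)$ has bounded mean square on good fields. We use the second on the regular fields and the Cauchy--Schwarz inequality on the rest. This shows that the mean of $|c-c_T|$ is $O(T^{-1/5})+o(1)$. Now let $T\to\infty$.
\end{proof}

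\begin{proof}[Proof of Theorem~\ref{main}]
The number of fields is $\sum_{D\le Y}N_K(Y/D)$. By (\ref{bad}) and the first part of Proposition~\ref{fiber}, the bad fields contribute $O(Y)$.

By Theorem~\ref{quartic}, the error terms in Proposition~\ref{fiber} with $D\asymp Y/2^i$ add up to $O(Y(\log Y)^\eps/(i+1))$. Their total is therefore $O(Y(\log Y)^{2\eps})$. By Proposition~\ref{mean} and partial summation, the main terms give
$$Y\sum_{K\ \text{good},\ D\le Y}\frac{c(K)}D\sim\frac{11}{96}\prod_p\Bigl(1-\frac1p\Bigr)^2m_p\cdot Y\log Y.$$
Since $Y\log Y=\frac12X^{1/2}\log X$, this is the asserted formula.

Finally, let $p\ge5$. Then all ramification is tame. As every conjugacy class of $W(D_4)$ is rational, $m_p$ is the sum of $p^{-{\rm ind}/2}$ over the thirteen classes. Listing the signed cycle types shows that the indices $0,2,4,6$ occur $1,2,6,4$ times, respectively.
\end{proof}

\begin{thebibliography}{99}

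\bibitem{ALWW} B. Alberts, R. J. Lemke Oliver, J. Wang, and M. M. Wood, Inductive methods for counting number fields, {\it J. Reine Angew. Math.} {\bf 835} (2026), 3--61.

\bibitem{BhII} M. Bhargava, Higher composition laws II, {\it Ann. of Math.} {\bf 159} (2004), 865--886.

\bibitem{Bh} M. Bhargava, The density of discriminants of quartic rings and fields, {\it Ann. of Math.} {\bf 162} (2005), 1031--1063.

\bibitem{BSS} M. Bhargava, A. Shankar, and A. Swaminathan, The second moment of the size of the 2-class group of monogenized cubic fields, preprint (2025).

\bibitem{BSTTTZ} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman, and Y. Zhao, Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves, {\it J. Amer. Math. Soc.} {\bf 33} (2020), 1087--1099.

\bibitem{BSW} M. Bhargava, A. Shankar, and X. Wang, Geometry-of-numbers methods over global fields I: Prehomogeneous vector spaces, arXiv:1512.03035.

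\bibitem{BS} M. Bhargava and A. Shnidman, On the number of cubic orders of bounded discriminant having automorphism group $C_3$, and related problems, {\it Algebra Number Theory} {\bf 8} (2014), 53--88.

\bibitem{CT} H. Cohen and F. Thorne, Dirichlet series associated to quartic fields with given cubic resolvent, {\it Res. Number Theory} {\bf 2} (2016), Art. 29.

\bibitem{6T7} {\it Counting sextic $S_4$-fields of type $6T7$}, arXiv:2612.14197.

\bibitem{EPW} J. Ellenberg, L. B. Pierce, and M. M. Wood, On $\ell$-torsion in class groups of number fields, {\it Algebra Number Theory} {\bf 11} (2017), 1739--1778.

\bibitem{Kl} J. Kl\"uners, The distribution of number fields with wreath products as Galois groups, {\it Int. J. Number Theory} {\bf 8} (2012), 845--858.

\bibitem{LS} R. J. Lemke Oliver and A. Smith, Faithful Artin induction and the Chebotarev density theorem, arXiv:2405.08383.

\bibitem{Ma} G. Malle, On the distribution of Galois groups, II, {\it Experiment. Math.} {\bf 13} (2004), 129--135.

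\bibitem{Wo} M. M. Wood, Parametrization of ideal classes in rings associated to binary forms, {\it J. Reine Angew. Math.} {\bf 689} (2014), 169--199.

\end{thebibliography}
\end{document}
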